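\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\LL}{\mathbb L}
\newcommand{\p}{\partial}\newcommand{\e}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\lag}{\langle}\newcommand{\rag}{\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\wn}[1]{[\![#1]\!]}
\newtheorem*{mta}{Theorem A}\newtheorem*{mtb}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
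\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Growth of Sobolev norms of arbitrary order for the unforced nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on the square two-dimensional torus, without potential or forcing. For every $s>1$, we construct arbitrarily small data in $H^s$ whose trajectories tend to infinity in $H^s$ and stay bounded in all Sobolev spaces of lower order. The part of the solution that depends on one variable is used as a control field. Its frequencies are tuned so that a prescribed tree of three-wave interactions becomes exactly resonant. The resulting cascade ends on an invariant torus of the one-dimensional equation, and this allows us to repeat it infinitely many times.

\medskip\noindent{\bf AMS subject classifications:} 35Q55, 35B40, 37K10, 37K45

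\medskip\noindent{\bf Keywords:} Nonlinear Schr\"odinger equation, growth of Sobolev norms, three-wave resonances, finite-gap solutions
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

This paper is about the long-time behaviour of the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{0.1}
i\p_t\psi=-\Delta\psi+|\psi|^2\psi,\qquad \psi(0)=\psi_0,
\end{equation}
on $\T^d=\R^d/2\pi\Z^d$. Conservation of mass and energy keeps the $H^1$ norm bounded. Bourgain~\cite{Bou00} asked whether the higher Sobolev norms can be unbounded. Duca and Nersesyan~\cite{DN} proved that, in regular Sobolev spaces (of order $s>2$ when $d=2$), this happens almost surely once a random potential is added to the equation. We show that unbounded trajectories exist in each of these spaces with no external field.

\begin{mta}
Let $d=2$. For any $s>1$ and $\e>0$, there is $\psi_0\in H^s$ with $\|\psi_0\|_{H^s}<\e$ such that the solution of \eqref{0.1} satisfies
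$$
\lim_{t\to+\infty}\|\psi(t)\|_{H^s}=+\infty,\qquad \sup_{t\ge0}\|\psi(t)\|_{H^\sigma}<\infty\quad\text{for all }\sigma<s.
$$
\end{mta}

A more general statement is Theorem~\ref{T:2.1}. It also gives the following instability result.

\begin{mtb}
Let $d\ge2$ and $s>d/2$. Every $H^s$-neighbourhood of a plane wave $Ae^{ik\cdot x}$, $A\in\C$, $k\in\Z^d$, contains the initial datum of a global solution of \eqref{0.1} such that $\|\psi(t)\|_{H^s}\to+\infty$ as $t\to+\infty$.
\end{mtb}

Arbitrarily large finite growth on $\T^2$ was obtained by Colliander et al.~\cite{CKSTT} and, with time estimates, by Guardia and Kaloshin~\cite{GK15}. Unbounded trajectories were found by Hani et al.~\cite{HPTV} on $\R\times\T^d$, and by G\'erard and Grellier~\cite{GG} for the Szeg\H{o} equation. The closest earlier result is due to Chen~\cite{Chen}, who recently answered the question of existence on the square torus for some $s>1$, with data of arbitrarily small norm.\footnote{We have seen only part of \cite{Chen} and make no claim about the exact range of exponents covered there. Our proof does not use that work.} The point of Theorem~A is that $s$ is prescribed and may be arbitrarily large, which to our knowledge is new. Our data have finite regularity, and we obtain no rate of growth. We do not decide whether a $C^\infty$ datum can have an unbounded Sobolev norm.

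Hani~\cite{Hani} proposed to construct unbounded trajectories by iterating instabilities. He proved the instability of plane waves in $H^s$ for $0<s<1$, and Guardia et al.~\cite{GHHMP} did the same for finite-gap tori. The latter paper identifies the obstacle to larger $s$: a non-zero background shifts the frequency of a mode of size $N$ by about $N^{-2}$. A perturbation that is small in $H^s$ has amplitude at most $N^{-s}$. The shift therefore destroys four-wave resonances when $s>1$, and three-wave resonances when $s\ge2$.

We compensate for this shift, separately for each interaction. Solutions depending only on the first variable form an integrable system. A small perturbation of such a solution $B$ can create finitely many space-time harmonics with independently adjustable frequencies. Each harmonic drives one process $k_1+k_2\to k_0$ through the term $\bar Bw^2$ of the equation for $w=\psi-B$. Thus $B$ plays the role that the control has in~\cite{DN}, or the external potential in~\cite{Bou99,Cha}.

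The processes are arranged in a binary tree that carries energy from the leaves to the root and multiplies the $H^s$ norm by a large factor. Auxiliary processes convert all the remaining waves into one-dimensional ones, so the solution converges exponentially to a new finite-gap solution. The construction can then be repeated at a much higher frequency. Successive steps are joined along stable directions, as in the transition chains of Arnold~\cite{Arn}. The use of Birkhoff coordinates and of invariant sublattices in this problem comes from~\cite{GHHMP}, and the selection of a generic finite set of resonant modes comes from~\cite{CKSTT}.

Section~\ref{S:1} recalls the integrable structure and states the result for one step. Section~\ref{S:2} derives the main theorems from it. The tree is constructed in Section~\ref{S:3} and the background in Section~\ref{S:4}. Section~\ref{S:5} treats the linearised equation, and Section~\ref{S:6} completes the construction of one step.

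\subsubsection*{Notation}
From now on $d=2$, the exponent $s>1$ is fixed, and $m=\lceil s\rceil$. Points of $\T^2$ are written $(x,y)$ and wave vectors $k=(l,\kappa)$. We identify $(l,0)$ with $l$.

\smallskip\noindent $\lag f\rag$ is the mean value of $f$, and $\cF f=\hat f$ is its Fourier transform. The norm of $H^\sigma$ is $\|\cdot\|_\sigma$, and $\dist_\sigma$ is the associated distance. The corresponding space of sequences on $\Z$ is $h^\sigma$, with standard basis $(\delta_k)$.

\smallskip\noindent A function is \emph{one-dimensional} if it does not depend on $y$, and \emph{transverse} if its mean in $y$ is zero. A wave vector is transverse if $\kappa\ne0$.

\smallskip\noindent For a positive integer $L$ not divisible by $5$, we set
$$
\LL_L=\{(l,\kappa)\in\Z\times L\Z:\ l+2\kappa\in5\Z\}.
$$
The space $E_L$ of functions with spectrum in $\LL_L$ is invariant under the flow. Its one-dimensional elements are the $2\pi/5$-periodic functions of $x$.

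\section{Preliminaries}\label{S:1}

The substitution $u=e^{2it\lag|\psi|^2\rag}\psi$ preserves all norms and transforms \eqref{0.1} into
\begin{equation}\label{1.1}
\cE(u):=i\p_tu+\Delta u-(|u|^2-2\lag|u|^2\rag)u=0 .
\end{equation}
Up to cubic terms, $\cE(B+w)$ equals $\cE(B)+\cL_Bw-Q_B(w)$, where
\begin{align*}
\cL_Bw&=i\p_tw+\Delta w-Vw-B^2\bar w+4\re\lag\bar Bw\rag B,\qquad V=2|B|^2-2\lag|B|^2\rag,\\
Q_B(w)&=\bar Bw^2+2B(|w|^2-\lag|w|^2\rag)-4\re\lag\bar Bw\rag w .
\end{align*}
Eq.~\eqref{1.1} is globally well posed in $H^\sigma(\T^2)$, $\sigma>1$, and in $L^2(\T)$, with real-analytic flow maps~\cite{Bou93}. By~\cite{Bou96,Sta},
\begin{equation}\label{1.2}
\|u(t)\|_s\le C(1+t)^C,\qquad t\ge0,
\end{equation}
where $C$ depends only on $s$ and on a bound for $\|u(0)\|_s$.

After a rescaling, the following proposition is contained in~\cite{GK14} for (i) and (ii), and in~\cite{KST} for (iii); see also~\cite[Section~3.1]{BKM}. Property (i) expresses that mass and momentum equal $\sum|z_k|^2$ and $\sum k|z_k|^2$. The expansion in (ii) is the quartic normal form at the origin.

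\begin{proposition}\label{P:1.1}
There is a symplectic map $\Phi$ which is a real-analytic diffeomorphism $H^j(\T)\to h^j$ for every integer $j\ge0$ and has the following properties.
\begin{enumerate}
\item[(i)] $\Phi$ preserves the $L^2$ norm, and $\Phi(e^{i\theta}b(\cdot+x_0))_k=e^{i(\theta+kx_0)}\Phi(b)_k$.
\item[(ii)] In the variables $z=\Phi(b)\in h^1$, Eq.~\eqref{1.1} on $\T$ reads $\dot z_k=-i\omega_kz_k$. Here $\omega_k=k^2+\tilde\omega_k$ is a real-analytic function of the actions $I_j=|z_j|^2$, and $\tilde\omega_k=-|z_k|^2+O(\|z\|_{h^1}^4)$ near the origin.
\item[(iii)] The maps $\Phi-\cF:H^j\to h^{j+1}$ and $\Phi^{-1}-\cF^{-1}:h^j\to H^{j+1}$ are real analytic for $j\ge1$.
\end{enumerate}
\end{proposition}

A one-dimensional solution $b$ is \emph{finite-gap} if $\Phi(b)$ has finite support. Its torus $\mathsf T(b)$ is the compact set of functions with the same actions.

\begin{lemma}\label{L:1.2}
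{\rm(i)} The map $z\mapsto d\Phi^{-1}(z)-\cF^{-1}$ is real analytic from $h^1$ to the space of bounded operators $h^{-1}\to L^2$.

{\rm(ii)} Near a finite-gap torus, the functions $\omega_k$ are Lipschitz for the $\ell^2$ norm, uniformly in $k$. Moreover, $|\omega_k(\zeta+\xi)-\omega_k(\zeta)|\le C\|\xi\|_{\ell^2}^2$ if $\zeta$ is close to the torus, $\xi$ is small, and their supports are disjoint.
\end{lemma}
\begin{proof}
As $\Phi$ is symplectic, $d\Phi^{-1}-\cF^{-1}=-i(d\Phi-\cF)^{\top}i$, the transpose being taken for the real scalar products. So this operator maps $h^{-2}$ to $H^{-1}$. It also maps $h^1$ to $H^2$, and (i) follows by interpolation.

The time-one map $z\mapsto(e^{-i\omega_k(z)}z_k)_k$ is real analytic on $\ell^2$. Restrict it to real sequences and divide its $k$-th component by $z_k$, using Taylor's formula when $k$ is outside the support of the torus. We find that the first two derivatives of $e^{-i\omega_k}$, hence those of $\omega_k$, are bounded uniformly in $k$. Since $\omega_k(\zeta+\xi)$ is even in $\xi$, we get (ii).
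\end{proof}

The next proposition describes one step of the cascade. Its proof occupies Sections~\ref{S:3}--\ref{S:6}.

\begin{proposition}\label{P:1.3}
Let $b\in E_L$ be a finite-gap solution, let $1<\sigma<s$, and let $\e,M>0$. There are a multiple $N$ of $L$ with $5\nmid N$, a number $\gamma>0$, a finite-gap solution $b^+\in E_N$, and a solution $U\in C(\R_+;H^m\cap E_N)$ such that:
\begin{enumerate}
\item[(a)] $\|U(0)-b(0)\|_s<\e$ and $\dist_\sigma(f,\mathsf T(b))<\e$ for all $f\in\mathsf T(b^+)$;
\item[(b)] $\sup_t\|U-b^+\|_\sigma<\e$ and $\sup_te^{3\gamma t}\|U-b^+\|_m<\infty$;
\item[(c)] for some $k$, we have $|k|^s|\hat f(k)|>M$ for all $f\in\mathsf T(b^+)$;
\item[(d)] for each solution $b'$ on $\mathsf T(b^+)$, the operator $\cL_{b'}$ has a right inverse on $E_N$-valued functions of $t\ge0$. It is bounded, uniformly in $b'$, for the norms $\sup_te^{2\gamma t}\|\cdot\|_\sigma$ and $\sup_te^{\gamma t}\|\cdot\|_s$.
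\end{enumerate}
\end{proposition}

\section{Growth of Sobolev norms}\label{S:2}

\begin{theorem}\label{T:2.1}
Let $\varphi\in H^s(\T)$ be $2\pi/5$-periodic and let $\e>0$. There is a solution $u$ of \eqref{1.1} such that $\|u(0)-\varphi\|_s<\e$, $\|u(t)\|_s\to+\infty$ as $t\to+\infty$, and $\sup_{t\ge0}\|u(t)\|_\sigma<\infty$ for all $\sigma<s$.
\end{theorem}

Theorem~A is the case $\varphi=0$. For Theorem~B, take $\varphi=A$, regard the solution as a function on $\T^d$, and apply a Galilean transformation.

We call a solution $v\in C(\R_+;H^s\cap E_L)$ \emph{$(b,L,\sigma,\e)$-close} if
$$
\|v(0)-b(0)\|_s\le\e,\qquad \sup_{t\ge0}\dist_\sigma(v(t),\mathsf T(b))\le\e .
$$

\begin{proposition}\label{P:2.2}
In the setting of Proposition~\ref{P:1.3}, there are $\e^+,C>0$ with the following property. For any $(b^+,N,\sigma,\e^+)$-close solution $v$, there is a $(b,L,\sigma,4\e)$-close solution $\tilde v$ such that $\|\tilde v(t)-v(t)\|_s\le Ce^{-\gamma t}$ for $t\ge0$.
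\end{proposition}
\begin{proof}
Here $o(1)$ refers to $\e^+\to0$ and is uniform in $v$.

{\it Step 1. A right inverse for $\cL_v$.} For $\mu\in(0,1)$, set
$$
\|f\|_{(t)}=\|f\|_\sigma+\mu e^{-\gamma t}\|f\|_s,\qquad \wn f=\sup_te^{2\gamma t}\|f(t)\|_{(t)} .
$$
The tame product estimate gives $\|fg\|_{(t)}\le C\|f\|_{(t)}\|g\|_{(t)}$, and the right inverses in (d) are bounded for $\wn\cdot$. The constants do not depend on $\mu$ or $t$.

Write $1=\sum\chi_j^2(t)$, where $\chi_j$ is supported in $[jT,(j+2)T]$ and $|\chi_j'|\le C/T$. For fixed $T$, continuity of the flow in $H^\sigma$ and \eqref{1.2} give solutions $b_j$ on $\mathsf T(b^+)$ with $\|v-b_j\|_{(t)}\le o(1)+C\mu$ on the support of $\chi_j$. Let $\cG_j$ be their right inverses, and set $\cG f=\sum\chi_j\cG_j(\chi_jf)$. Then
$$
\cL_v\cG f-f=\sum_j\big(i\chi_j'+\chi_j(\cL_v-\cL_{b_j})\big)\cG_j(\chi_jf).
$$
This operator has norm at most $C(T^{-1}+\mu)+o(1)$. Fix $T$ large and $\mu$ small. For small $\e^+$, a Neumann series gives a right inverse of $\cL_v$, bounded uniformly in $v$.

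{\it Step 2. The nonlinear problem.} Let $w=U-b^+$. We look for $\tilde v=v+w+e$ on $[t_0,\infty)$. Since $v$, $b^+$, and $b^++w$ are solutions,
$$
\|\cE(v+w)\|_{(t)}\le C\|v-b^+\|_{(t)}\|w\|_{(t)}.
$$
The first factor is bounded, and it is $o(1)$ on compact time intervals. The second is $O(e^{-3\gamma t})$. Hence $\wn{\cE(v+w)}=o(1)$. The equation for $e$ is
$$
\cL_ve=-\cE(v+w)+O\big((\|w\|_{(t)}+\|e\|_{(t)})\|e\|_{(t)}\big),
$$
with the corresponding Lipschitz bound for the last term. If $t_0$ is fixed large enough, the contraction principle gives a solution with $\wn e=o(1)$.

Now $\|\tilde v(t_0)-U(t_0)\|_s=o(1)$. Continuing $\tilde v$ backwards, we get $\|\tilde v-v-w\|_s=o(1)$ on $[0,t_0]$. The conclusion follows from (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2.1}]
Choose a finite-gap solution $b_0\in E_1$ with $\|b_0(0)-\varphi\|_s<\e/2$. Let $L_0=1$ and $\e_0=\e/2$, and let $\sigma_j>1$ increase to $s$. Apply Propositions~\ref{P:1.3} and~\ref{P:2.2} inductively to $b_{j-1}$, $L_{j-1}$, $\sigma_j$, $\e_{j-1}/4$, and $M=2j$. This gives $b_j,L_j,\e_j,\gamma_j,C_j$. By (c), we can take $\e_j$ so small that
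\begin{equation}\label{2.1}
\dist_{\sigma_j}(f,\mathsf T(b_j))\le2\e_j\quad\Longrightarrow\quad\|f\|_s\ge j .
\end{equation}

The solution $b_n$ is $(b_n,L_n,\sigma_n,\e_n)$-close. Applying Proposition~\ref{P:2.2} for $j=n,n-1,\dots,1$, we obtain a solution $u_n$ with $\|u_n(0)-b_0(0)\|_s\le\e_0$ and
$$
\dist_{\sigma_j}(u_n(t),\mathsf T(b_j))\le\e_j+\sum_{i\le j}C_ie^{-\gamma_it},\qquad t\ge0,\quad j\le n .
$$
A subsequence of $u_n(0)$ converges weakly in $H^s$ and strongly in every $H^{\sigma_j}$. The solution $u$ issued from the limit satisfies the same inequalities for all $j$. They show that $u$ is bounded in each $H^{\sigma_j}$ and, by \eqref{2.1}, that $\|u(t)\|_s\to+\infty$.
\end{proof}

\section{A finite-dimensional cascade}\label{S:3}

Take a full binary tree of depth $J\ge2$, and attach to its root a non-zero horizontal vector $K_*$. For each node $P$ that is not a leaf, choose a slope $\xi_P$. The two children of $P$ are its orthogonal projections on the lines of slopes $\xi_P$ and $-1/\xi_P$. For each node $K=(l_K,\kappa_K)$ of depth at least $2$, set
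$$
n_K=(|K|^2/l_K,0),\qquad K'=n_K-K .
$$
Let $\Lambda$ be the set of all these vectors, and let $\Lambda_0$ consist of $K_*$ and the $n_K$.

A \emph{triad} consists of a \emph{top} and two orthogonal \emph{legs} whose sum is the top. The \emph{main} triads are formed by a node and its two children. The \emph{auxiliary} triads have top $n_K$ and legs $K,K'$. We number the triads $1,\dots,r$, starting from the root, so that each one after the first shares exactly one vector with the preceding ones. The shared vector is the top for a main triad and the leg $K$ for an auxiliary one.

\begin{lemma}\label{L:3.1}
One can choose $\Lambda\subset\LL_1$ with the following properties.
\begin{enumerate}
\item[(i)] The vectors are distinct and have non-zero first coordinates. The two legs of a triad have different first coordinates. If $K\notin\Lambda_0$, then $5\nmid\kappa_K$.
\item[(ii)] Two orthogonal vectors of $\Lambda$ are either the legs of a triad, or of the form $K',\tilde K'$ for two siblings $K,\tilde K$. If $K_1\ne K_2$ belong to $\Lambda$ and $(K_1-K_2)\perp K_2$, then they are the top and a leg of a triad.
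\item[(iii)] For siblings $K,\tilde K$ of depth at least $2$, taken in either order, $l_{K'}+l_{\tilde K'}\ne0$ and
$$
\frac{l_{\tilde K'}(l_K+l_{K'})}{l_K(l_{K'}+l_{\tilde K'})}\notin\Z .
$$
\item[(iv)] $\sum_{\rm leaves}|K|^{2s}\le(2/3)^{J(s-1)}|K_*|^{2s}$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\it Step 1. Real conditions.} Leave aside the congruence in (i). Each relation forbidden by (i) or (ii) is a rational equation in the slopes. We check that none holds identically, adding two children at a time. This is clear for the children of the root. For the children of $P=(l,\kappa)$, $\kappa\ne0$, with slope $\xi$, we have $n_K=l+\kappa\xi$, $n_{\tilde K}=l-\kappa/\xi$, and
$$
K=\frac{n_K(1,\xi)}{1+\xi^2},\quad \tilde K'=\frac{n_{\tilde K}(1,\xi)}{1+\xi^2},\quad
K'=\frac{n_K\xi(\xi,-1)}{1+\xi^2},\quad \tilde K=\frac{n_{\tilde K}\xi(\xi,-1)}{1+\xi^2}.
$$
A relation between a new vector and an old vector $Y$ confines the new one to a line orthogonal to $Y$, or to the circle with diameter $[0,Y]$. The only new vectors that stay on a line are $n_K,n_{\tilde K}$, and $Y$ is not vertical. The only bounded ones are $K,\tilde K$, which forces $Y=P$.

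Among the six new vectors, the orthogonal pairs are read off from their directions. Their scalar products with $(1,\xi)$ equal $n_K$ for $K$ and $n_K$, equal $n_{\tilde K}$ for $\tilde K'$ and $n_{\tilde K}$, and vanish for $\tilde K$ and $K'$. The direction $(\xi,-1)$ is symmetric, and the six first coordinates are distinct functions of $\xi$. So only the listed relations hold identically.

The quotient in (iii) equals $(1+\xi^2)n_{\tilde K}/(\xi^2n_K+n_{\tilde K})$. It tends to $1$ as $\xi\to0$ and to $0$ as $\xi\to\infty$, so it is not constant. Finally, (iv) holds if every child satisfies $|K|^2<\frac23|P|^2$. All these conditions therefore hold on a non-empty open set of real slopes.

{\it Step 2. Congruences.} Take $K_*=(5,0)$. Let $\iota\in\Z_5$ satisfy $\iota^2=-1$ and $\iota\equiv2$ modulo $5$, and use the coordinates $X=l+\iota\kappa$, $Y=l-\iota\kappa$. With $z=(1+\iota\xi)/(1-\iota\xi)$, the children of $(X,Y)$ are $\frac12(X\pm zY,\,Y\pm X/z)$. Choose $z=5$ at the root and $z=X/(2Y)$ at the other nodes. Then every node other than the root has $0\ne X\in5\Z_5$ and $Y$ a unit. Thus $l_K$ and $\kappa_K$ are units, and $n_K=XY/l_K\in5\Z_5$.

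These conditions are open in the $5$-adic topology. By weak approximation, some rational slopes satisfy them together with those of Step~1. It remains to multiply $\Lambda$ by an integer prime to $5$.
\end{proof}

Consider the real system
\begin{equation}\label{3.1}
\mathsf a_K'=\sum_{K\text{ is the top}}\mathsf a_{K_1}\mathsf a_{K_2}-\sum_{K\text{ is a leg}}\mathsf a_{K_0}\mathsf a_{K_1},\qquad K\in\Lambda,
\end{equation}
where each sum runs over triads and the factors are indexed by their two other vectors.

\begin{lemma}\label{L:3.2}
For small $\eta>0$, system \eqref{3.1} has a bounded solution on $\R_+$ with the following properties. We have $\mathsf a_K(0)=1$ on the leaves and $|\mathsf a_K(0)|\le\eta$ elsewhere. Moreover, $\mathsf a(\tau)=\mathsf a^\infty+O(e^{-\eta\tau/2})$, where $\mathsf a^\infty$ is supported in $\Lambda_0$, $\mathsf a^\infty_{K_*}\ge1/2$, and $|\mathsf a_{n_K}^\infty|=\eta$.
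\end{lemma}
\begin{proof}
For a node $K$ of depth $j$, put $\mathsf a_K=X_j$, $\mathsf a_{K'}=Y_j$, and $\mathsf a_{n_K}=Z_j$. With $X_{J+1}=Y_1=Z_1=0$, the system becomes
\begin{gather*}
X_0'=X_1^2,\qquad X_j'=X_{j+1}^2-X_{j-1}X_j-Y_jZ_j\quad(1\le j\le J),\\
Y_j'=-X_jZ_j,\qquad Z_j'=X_jY_j\quad(2\le j\le J).
\end{gather*}
It conserves $E=\sum X_j^2+\sum Z_j^2$ and each $Y_j^2+Z_j^2$. Start from $X=(0,\dots,0,1)$, with $(Y,Z)$ in the torus $\{Y_j^2+Z_j^2=\eta^2,\ 2\le j\le J\}$.

The map $(Y,Z)(0)\mapsto(Y,Z)(T)$ of this torus is homotopic to the identity, hence onto. Choose data for which $Z_j(T)=\eta$ for all $j$. Since $X_0$ is non-decreasing,
\begin{equation}\label{3.2}
X_0(\tau)^2\le E-(J-1)\eta^2
\end{equation}
for $\tau\le T$. Letting $T\to\infty$ along a subsequence, we obtain a solution satisfying \eqref{3.2} for all $\tau\ge0$.

On any trajectory in its $\omega$-limit set, $X_0$ is constant, so $X_1=X_2=0$. Suppose that $X_1=\dots=X_j=0$ there, with $2\le j<J$. Then $X_{j+1}^2=Y_jZ_j$ is constant. If it were non-zero, the point $(Y_{j+1},Z_{j+1})$ would rotate uniformly. This is impossible, since $Y_{j+1}Z_{j+1}=X_{j+2}^2\ge0$. Hence $X_j\to0$ for all $j\ge1$.

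Conservation of $E$ and \eqref{3.2} now give $Z_j^2\to\eta^2$, $Y_j\to0$, and $X_0(\infty)^2\ge1-J\eta^2$. The vector $(X_1,\dots,X_J,Y_2,\dots,Y_J)$ tends to zero and solves a linear system whose matrix converges to a hyperbolic one, with eigenvalues $-X_0(\infty)$ and $\pm\eta$. It is therefore $O(e^{-\eta\tau/2})$, and the other variables converge at least as fast.
\end{proof}

We now fix the data of Proposition~\ref{P:1.3}. By Lemma~\ref{L:3.1}(iv), we can choose $J$, then $\Lambda$, then $\eta$, so that
\begin{equation}\label{3.3}
16M^2\sum_{K\in\Lambda}\big(|K|/|K_*|\big)^{2s}\mathsf a_K(0)^2<\e^2/16 .
\end{equation}

\section{Resonant potentials}\label{S:4}

In this section we perturb $b$ so as to create one harmonic for each triad.

\subsection{A periodic torus}

Let $S\subset5\Z$ be a finite set containing the support of $\Phi(b)$, with $|S|\ge r$. For $I\in(0,\infty)^S$, let $B^I(\theta,x)=\Phi^{-1}(\sum_{k\in S}\sqrt{I_k}e^{i\theta_k}\delta_k)$. By Proposition~\ref{P:1.1}(i), this is a function of the angles $\theta_k+kx$. Let $D=-\omega\cdot\p_\theta$, and let $[\,\cdot\,]$ be the mean over $\theta$.

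Let $\cJ$ be a finite set of indices $q\notin S$, each with a sign $\epsilon_q$. Differentiate $\Phi^{-1}$ and $\overline{\Phi^{-1}}$ once for each $q\in\cJ$, in $z_q$ if $\epsilon_q=1$ and in $\bar z_q$ otherwise. On the torus, write the results as $e^{ip_\cJ x}f_\cJ$ and $e^{ip_\cJ x}g_\cJ$, where $p_\cJ=\sum\epsilon_qq$. Thus $f_\emptyset=B^I$ and $g_\emptyset=\overline{B^I}$. These are functions of the angles $\theta_k+kx$. By the Cauchy estimates in $\ell^2$, all their derivatives are bounded uniformly in the indices. With $\Omega_\cJ=\sum\epsilon_q\omega_q$, Eq.~\eqref{1.1} gives
\begin{equation}\label{4.1}
\begin{aligned}
\big(\Omega_\cJ+iD-(p_\cJ-i\p_x)^2+2\lag|B^I|^2\rag\big)f_\cJ&=\sum f_{\cJ_1}f_{\cJ_2}g_{\cJ_3},\\
\big(-\Omega_\cJ-iD-(p_\cJ-i\p_x)^2+2\lag|B^I|^2\rag\big)g_\cJ&=\sum g_{\cJ_1}g_{\cJ_2}f_{\cJ_3}.
\end{aligned}
\end{equation}
The sums run over the decompositions of $\cJ$ into three disjoint, possibly empty, sets.

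\begin{lemma}\label{L:4.1}
Locally uniformly in $I$, we have $\tilde\omega_q=\mu(I)q^{-2}+O(|q|^{-3})$ as $|q|\to\infty$, where $\mu(I)=[V^2/4-|B^I|^4/2]$.
\end{lemma}
\begin{proof}
Take $\cJ=\{q\}$ and $\epsilon_q=1$, and write $B=B^I$. By Lemma~\ref{L:1.2}(i), $f=1+O(q^{-1})$ with all derivatives. Then \eqref{4.1} gives $g=-\bar B^2/(2q^2)+O(q^{-3})$ and
$$
(\tilde\omega_q+iD+2iq\p_x+\p_x^2)f=Vf+B^2g .
$$
As $\lag V\rag=0$, it follows that $\tilde\omega_q=O(q^{-1})$ and $f-\lag f\rag=W/(2iq)+O(q^{-2})$, where $W$ is the primitive of $V$ with zero mean. Since $[WV]=[W^2V]=[WDW]=0$,
$$
[Vf]=-[Wf_x]=-\frac1{2iq}[W(Vf-iDf-f_{xx})]+O(q^{-3})=\frac{[V^2]}{4q^2}+O(q^{-3}).
$$
It remains to take the mean of the equation for $f$.
\end{proof}

The analytic function $\mu$ does not vanish at a non-zero plane wave. The Jacobian of $I\mapsto(\tilde\omega_k)_{k\in S}$ does not vanish at the origin. We can therefore fix $I^0\in(0,\infty)^S$, as close as we like to the actions of $b$, at which both are non-zero and all $\tilde\omega_k$, $k\in S$, are rational.

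\begin{lemma}\label{L:4.2}
There are a basis $\alpha_1,\dots,\alpha_{|S|}\in\Z^S$ of $\R^S$ and integers $j_i\ge1$ such that $\alpha_i\cdot\tilde\omega(I^0)\in50\Z$ and the coefficient of $e^{i\alpha_i\cdot\theta}$ in $(\overline{B^{I^0}})^{j_i+1}$ is non-zero.
\end{lemma}
\begin{proof}
Let $f(\theta)=\overline{B^{I^0}}(\theta,0)$, and let $G\subset\T^S$ be the finite group generated by $2\pi\tilde\omega(I^0)/50$. If the assertion fails, all the sums $\sum_{g\in G}f(\theta+g)^k$, $k\ge2$, are constant along some direction $v\ne0$. These sums determine the non-zero values among the $f(\theta+g)$. Hence $f$ takes finitely many values on each line of direction $v$, and so it is constant on that line. Then $v\cdot\p_\theta B^{I^0}=0$ for all $x$, which contradicts the invertibility of $d\Phi^{-1}$.
\end{proof}

\subsection{New modes}

Let $\rho$ be a large integer and let $R=\rho^2$. We write $X\lesssim Y$ or $X=O_*(Y)$ if $|X|\le\rho^CY$, with $C$ independent of $\rho$. We shall choose $N\in[e^\rho,2e^\rho]$. A quantity is \emph{negligible} if it is $O(N^{-C})$ for $C$ as large as we need.

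We choose finitely many \emph{scales}. The first is about $\rho^{10}$, and each new one is comparable to the square of the largest number chosen before it. The first $|S|-r$ scales are denoted $\mathsf q_i$, $i>r$. We then go through the triads in order, and assign a shift $h_K\in5\Z$ to each $K\in\Lambda$, starting with $h_{K_*}=0$.

Consider the $i$-th triad. Let the first coordinates of its legs be in the ratio $a_1:a_2$ of coprime integers. For an auxiliary triad, the first leg is $K$. We impose on the shifts $h_0$ of the top and $h_1,h_2$ of the legs the relations
\begin{equation}\label{4.2}
h_1-h_0=ta_2,\qquad h_2-h_0=-ta_1,
\end{equation}
with $t=t_i$ to be determined, and we set
$$
p_i=h_1+h_2-h_0,\qquad \nu_i=h_1^2+h_2^2-h_0^2=p_i^2+2t^2a_1a_2 .
$$
Whatever $N$ is, the wave vectors $k_K=NK+(h_K,0)$ of the triad then satisfy
\begin{equation}\label{4.3}
k_1+k_2-k_0=(p_i,0),\qquad |k_1|^2+|k_2|^2-|k_0|^2=\nu_i .
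\end{equation}
One shift $h$ is already known. The other two are $h+tu_1$ and $h+tu_2$, where
$$
(u_1,u_2,\epsilon)=(a_2,-a_1,1)\ \text{ (main)},\qquad (u_1,u_2,\epsilon)=(-a_1-a_2,-a_2,-1)\ \text{ (auxiliary)}.
$$

Let $q_1<\dots<q_j$, $j=j_i$, be the next scales, taken in $5\Z$. We look for two more indices $q=h+tu_1+y_1$ and $q'=h+tu_2+y_2$ such that the multi-index
$$
\beta_i=\delta_q+\epsilon(\delta_{q'}+\delta_{q_1}+\dots+\delta_{q_j}+\alpha_i)
$$
has wave number $p_i$ and integer frequency $\nu_i$. This means that
$$
q+\epsilon q'+p'=p_i,\qquad q^2+\epsilon q'^2+\nu'=\nu_i,
$$
where $p'=\epsilon(\sum_k(\alpha_i)_kk+\sum q_\iota)$ and $\nu'=\epsilon(\alpha_i\cdot\omega(I^0)+\sum q_\iota^2)$. To solve these equations, divide all wave numbers by $5$ and all frequencies by $25$. By Lemma~\ref{L:4.2}, $p'$ and $\nu'$ are then integers of the same parity. With $\varsigma=-\epsilon h-p'$, the equations become
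$$
y_1+\epsilon y_2=\varsigma,\qquad 2t(u_1y_1+\epsilon u_2y_2)=-\epsilon h^2-\nu'-2hy_1-y_1^2-\epsilon(2hy_2+y_2^2).
$$
Choose the residue of $q_j$ so that $u_2\varsigma\equiv1$ modulo $u_1-u_2$, and take
$$
y_1=\frac{1-u_2\varsigma}{u_1-u_2},\qquad \epsilon y_2=\frac{u_1\varsigma-1}{u_1-u_2}.
$$
Then $u_1y_1+\epsilon u_2y_2=1$, and the right-hand side of the second equation is even. So $t$ is an integer, and
$$
2t\sim-q_j^2\Big(\epsilon+\frac{u_2^2+\epsilon u_1^2}{(u_1-u_2)^2}\Big).
$$
The bracket is positive if $\epsilon=1$ and equals $-2u_1/(u_1-u_2)$ if $\epsilon=-1$. Thus $|t|\asymp q_j^2$, and the numbers $|q|$, $|q'|$, $|q-q'|$, $|p_i|$ are all comparable to $|t|$. Moreover,
\begin{equation}\label{4.4}
(q'/q)^2=(u_2/u_1)^2(1+\varpi),\qquad |\varpi|\asymp|t|^{-1/2}.
\end{equation}
Indeed, $y_2/u_2-y_1/u_1\sim\varsigma(\epsilon u_1^2+u_2^2)/(u_1u_2(u_1-u_2))$, and $a_1a_2>0$ for an auxiliary triad.

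Let $S'$ be the union of $S$ and all the new indices.

\begin{lemma}\label{L:4.3}
Let $\cJ=\{q_1,\dots,q_j,q,q'\}$, with the signs appearing in $\beta_i$. Uniformly for $I$ near $I^0$, the coefficient of $e^{i\epsilon\alpha_i\cdot\theta}$ in $f_\cJ$ has modulus $(\phi_i(I)+o(1))\,t^{-2}\prod q_\iota^{-2}$ as $\rho\to\infty$, where $\phi_i$ is continuous and positive.
\end{lemma}
\begin{proof}
In the auxiliary case we take complex conjugates. It then suffices to study $g_\cJ$, with sign $-1$ for $q$ and $+1$ for all the other indices.

For every subset of $\cJ$ with at least two elements, both divisors $\pm\Omega-p^2$ in \eqref{4.1} exceed $|p|$ by a factor at least $q_1/C$. All indices are bounded by a power of $q_1$, and all derivatives of $f$ and $g$ are bounded. So we may solve \eqref{4.1} by finitely many iterations, dividing the right-hand sides by these divisors. Single indices are covered by the proof of Lemma~\ref{L:4.1}.

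Let $\cJ'$ be a subset of $\{q_1,\dots,q_j\}$ with $n$ elements and largest element $q_*$. Let $F$ and $G$ denote $f$ and $g$ multiplied by $\prod_{\cJ'}q_\iota^2$. The following estimates are proved by induction on $n$.

{\it Sets $\cJ'$.} The divisor for $f$ is comparable to the product of the two largest indices, and the divisor for $g$ is $-2q_*^2(1+o(1))$. Hence $F_{\cJ'}\sim q_*^2$ if $n=1$, and $F_{\cJ'}=o(q_*^2)$ if $n\ge2$. The leading terms in the equation for $g$ are those with $\cJ_3=\{q_*\}$. This gives
$$
G_{\cJ'}=(-1/2)^nn!\,(\overline{B^I})^{n+1}+o(1).
$$
In particular, for these sets $G=O(1)$, $F=O(t)$, and a product of two factors $F$ with disjoint index sets is $o(t^2)$.

{\it Sets containing one of $q,q'$.} For $n\ge1$, the divisors are comparable to $|t|q_*$ and $t^2$. If the sign is $+1$, we get $F=\mathbf 1_{n=0}+o(1)$ and $G=O(t^{-2})$. If the sign is $-1$, we get $G=\mathbf 1_{n=0}+o(1)$ and $F=o(1)$.

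{\it Sets containing both.} Both divisors are comparable to $t^2$. In the main case, the two normalised right-hand sides of \eqref{4.1} are $2G_{\cJ'}+o(1)$ and $O(t^{-2})$. In the auxiliary case, they are $O(t)$ and $2G_{\cJ'}+o(1)$.

In both cases, the function we need is $t^{-2}\prod q_\iota^{-2}\,(C(\overline{B^I})^{j+1}+o(1))$, with a constant $C\ne0$. Lemma~\ref{L:4.2} completes the proof.
\end{proof}

\begin{lemma}\label{L:4.4}
One can choose $N\in[e^\rho,2e^\rho]$, divisible by $L$ but not by $5$, with the following property. Let $n\in\Lambda_0$ and $i\le r$, and let $k,k'\in\LL_N$ be transverse, with
$$
k+k'=k_n+(p_i,0),\qquad |k|^2+|k'|^2=|k_n|^2+\nu_i .
$$
Then $n$ is the top of the $i$-th triad, and $k,k'$ are the wave vectors of its legs.
\end{lemma}
\begin{proof}
Write $k=(l,N\kappa)$ and $k'=(l',-N\kappa)$. Only finitely many $\kappa$ can occur, and
$$
(l-l')^2=(Nn+h_n-p_i)^2-4N^2\kappa^2+4t_i^2a_1a_2 .
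$$
The right-hand side is a polynomial in $N$ with leading coefficient $d=n^2-4\kappa^2$ and other coefficients $O_*(1)$.

Suppose that its discriminant is non-zero. Then it is a square for at most $O_*(e^{\rho/2})$ values of $N$ in our interval. This is clear if $d\le0$, and there are no such values if $d$ is a positive square. Otherwise, two such values satisfy $\dist((N-N')\sqrt d,\Z)\lesssim e^{-\rho}$, so $|N-N'|\gtrsim e^\rho$. We choose $N$ outside these exceptional sets.

The discriminant vanishes exactly when $\kappa^2(h_n-p_i)^2=d\,t_i^2a_1a_2$. If $n$ is not in the $i$-th triad, then by \eqref{4.2} the number $h_n-p_i$ is a fixed linear combination of $t_1,\dots,t_r$ involving some $t_\iota$ with $\iota\ne i$. The scales being separated, the equality fails. If $n$ is the top of the $i$-th triad, the equality determines $|\kappa|$. The solutions are then the legs and their reflections in the horizontal axis. The reflections are not in $\LL_N$, by Lemma~\ref{L:3.1}(i).
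\end{proof}

\subsection{Non-resonance}

Let $C_*$ be a large constant, and set
$$
c=\rho^{-C_*},\qquad a=4M(N|K_*|)^{-s},\qquad \la=2ac,\qquad \gamma=\eta\la/8 .
$$
Note that $a\lesssim\la$. Let $\zeta(\theta)=\sum_{k\in S'}|\zeta_k|e^{i\theta_k}\delta_k$. For $k\in S$, we take $|\zeta_k|^2=I_k$, with $I$ near $I^0$. The $j_i+2$ new indices of the $i$-th triad all receive the amplitude
$$
x_i\Big(c\,t_i^2\prod q_\iota^2\big/\phi_i(I^0)\Big)^{1/(j_i+2)},\qquad x_i\in[1/2,2].
$$
For large $C_*$, these amplitudes are smaller than any prescribed negative power of $\rho$. In particular, the new modes tend to zero in $h^{m}$. We write
$$
B(\theta,x)=\Phi^{-1}(\zeta(\theta))=\sum_{\alpha\in\Z^{S'}}B_\alpha e^{i(\alpha\cdot\theta+p(\alpha)x)},\qquad p(\alpha)=\sum\alpha_kk .
$$
Only harmonics with $\sum\alpha_k=1$ occur. Analyticity gives
\begin{equation}\label{4.5}
|B_\alpha|\le Ce^{-|\alpha|/C}\prod_{q\in S'\setminus S}(C|\zeta_q|)^{|\alpha_q|},
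\end{equation}
so the harmonics with $|\alpha|>R$ are negligible.

Let $\Gamma$ be the lattice generated by $\beta_1,\dots,\beta_r$. An element $\sum n_i\beta_i$ with $\sum n_i=1$ is either some $\beta_i$ or has $\sum|n_i|\ge3$. Lemma~\ref{L:4.3} and \eqref{4.5} therefore give
\begin{equation}\label{4.6}
|B_{\beta_i}|=c\,x_i^{j_i+2}\Big(\frac{\phi_i(I)}{\phi_i(I^0)}+o(1)\Big),\qquad \sum_{\alpha\in\Gamma\setminus\{\beta_1,\dots,\beta_r\}}|B_\alpha|=o(c).
\end{equation}

The final torus will be that of $z^+=\zeta+a\sum_{n\in\Lambda_0}\mathsf a_n^\infty\delta_{k_n}$. From now on, $\omega=(\omega_k(z^+))_{k\in S'}$, $D=-\omega\cdot\p_\theta$, and $\nu(\alpha)=\alpha\cdot\omega$. Define
$$
\xi_i=\nu(\beta_i)-\nu_i\quad(i\le r),\qquad \xi_i=\nu(\alpha_i)-\alpha_i\cdot\omega(I^0)-\mathsf q_i^{-2}\quad(i>r).
$$
We call the parameters $(I,x_1,\dots,x_r)$ \emph{admissible} if $|\xi_i|\le N^{-1/2}$ for all $i$.

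\begin{lemma}\label{L:4.5}
Let the parameters be admissible and let $|\alpha|\le2R$. If $\alpha\notin\Gamma$, then $\dist(\nu(\alpha),\Z)\gtrsim1$. If $\alpha\in\Gamma$, then $\dist(\nu(\alpha),\Z)\lesssim N^{-1/2}$, and $p(\alpha)\ne0$ unless $\alpha=0$.
\end{lemma}
\begin{proof}
The assertions for $\alpha\in\Gamma$ follow from the definition of $\xi_i$ and from $|p_i|\asymp|t_i|$. In general, write
$$
\alpha=\sum_{i\le r}n_i\beta_i+\sum_{i>r}n_i\alpha_i+\sum_{q\in S'\setminus S}n'_q\delta_q .
$$
The coefficients are rational, of size $O(R)$, with bounded denominators. Up to a rational number with bounded denominator and an error $O_*(N^{-1/2})$, the frequency $\nu(\alpha)$ equals
\begin{equation}\label{4.7}
\sum_{i>r}n_i\mathsf q_i^{-2}+\sum_qn_q'\tilde\omega_q .
\end{equation}
This sum is $o(1)$. If $\alpha\notin\Gamma$, one of its coefficients is non-zero. By Lemmas~\ref{L:1.2} and~\ref{L:4.1}, $\tilde\omega_q=\mu(I)q^{-2}+O(|q|^{-3})$, with $\mu(I)\ne0$.

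Consider the smallest scale with a non-zero coefficient. If it is some $\mathsf q_i$ or $q_\iota$, its term dominates \eqref{4.7}. Suppose that it is the scale $t$ of a pair $q,q'$. The contribution of the pair is at least $C^{-1}t^{-2}$ if $n_q'u_2^2+n'_{q'}u_1^2\ne0$. Otherwise it is at least $C^{-1}|t|^{-5/2}$, by \eqref{4.4}. Larger scales contribute $O(Rt^{-4})$. In all cases, the modulus of \eqref{4.7} is $\gtrsim1$.
\end{proof}

\section{The linearised equation}\label{S:5}

For $f\in E_N$ and $0\le j\le m$, set
$$
|f|_j^2=\sum_k\mathsf w(k)^{2j}|\hat f(k)|^2,\qquad \mathsf w(l,\kappa)=\max(1,|l|/N')+|\kappa|/N',\qquad N'=N/c^2 .
$$
Since $m\ge2$ and $\kappa\in N\Z$, we have $\|\hat f\|_{\ell^1}\lesssim N^{1/2}|f|_m$, and hence
\begin{equation}\label{5.1}
|fg|_j\lesssim N^{1/2}|f|_m|g|_j .
\end{equation}
Multiplication by $B$, or by a wave of frequency $O(N)$, is bounded uniformly in $N$. Operator bounds below refer to all the norms $|\cdot|_j$.

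Fix $c_0>0$, sufficiently small in terms of $\Lambda$. A mode is \emph{high} if $|l|\ge c_0N$, and \emph{low} otherwise. A \emph{low block} is the set of low modes with a given $\kappa$. Let $\Pi$ be the projection on the low block with $\kappa=0$.

\subsection{Reduction and tuning}

Write $\cL_B=i(\p_t-\cA(\theta))$.

\begin{lemma}\label{L:5.1}
For admissible parameters, there are an operator $T(\theta)$ and an operator $\cA^0=-i\Omega+H(\theta)$, depending continuously on the parameters, such that
$$
(D-\cA)T=T(D-\cA^0)+O_*(a^2),\qquad T-1=O_*(N^{-1}),\qquad \p_\theta T=O_*(N^{-1}).
$$
Here $\Omega$ is a real Fourier multiplier with $\Omega_k=|k|^2+O_*(N^{-1})$, and $\Omega_{k_n}=\omega_{k_n}(z^+)$ for $n\in\Lambda_0$. The operator $H=O(1)$ vanishes on high modes, preserves each low block, and is skew-adjoint on the transverse blocks. Finally, $(1-\Pi)T^{-1}\p_\theta B$ is negligible.
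\end{lemma}
\begin{proof}
We work in the Banach algebras of operators
$$
w\mapsto\sum_\alpha e^{i(\alpha\cdot\theta+p(\alpha)x)}(M_\alpha^+w+M_\alpha^-\bar w),
$$
where $M_\alpha^\pm$ are Fourier multipliers, with the norms $\sum e^{\delta|\alpha|}(\sup|M_\alpha^+|+\sup|M_\alpha^-|)$. By \eqref{4.5}, $\cA=i\Delta+Y$ with $Y=O(1)$ for a small fixed $\delta$, and $Y$ is Hamiltonian. The entries of the non-local term that involve a high mode are negligible, and we discard them. Entries with $|\alpha|>R$ become negligible when $\delta$ is halved.

We remove three kinds of entries $k\to k'$ with $|\alpha|\le R$.
\begin{enumerate}
\item[(1)] Antilinear entries that do not lie within the range of $\Pi$. Their divisor $|k|^2+|k'|^2-\nu(\alpha)$ is at least $N^2/C$.
\item[(2)] Linear entries with $k\ne k'$ that involve a high mode. Their divisor $|k'|^2-|k|^2-\nu(\alpha)$ has modulus at least $N/C$.
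\item[(3)] Linear entries with $k=k'$ high and $\alpha\ne0$. Then $p(\alpha)=0$, so $|\nu(\alpha)|\gtrsim1$ by Lemma~\ref{L:4.5}.
\end{enumerate}
Let $Y_{\rm rem}$ be the sum of these entries. Division gives a Hamiltonian solution $G$ of $[i\Delta,G]-DG=-Y_{\rm rem}$, and we conjugate by $e^G$.

At the first step there are no entries of kind (3), because $\lag V\rag=0$. So $G$ and the new $Y_{\rm rem}$ are $O(N^{-1})$. At later steps, the part of $G$ of kind (3) commutes with the entries that are kept, and the rest of $G$ gains a factor $N^{-1}$. Each step thus multiplies the norm of $Y_{\rm rem}$ by $O_*(N^{-1})$. After finitely many steps it is negligible.

What remains is diagonal and constant on high modes, and complex linear on transverse modes. Being Hamiltonian, it is skew-adjoint there. The last assertion follows from the exponential decay of the entries of $T^{-1}$ in $\alpha$.

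It remains to identify $\Omega_k$ for $k=k_n$. By Lemma~\ref{L:1.2}, the frequencies at $z^+$ and at $\zeta$ differ by $O(a^2)$. Along the solution issued from $\zeta$, the function $w=Te^{i(kx-\Omega_kt)}$ therefore solves the linearised equation up to $O_*(a^2)$. The component $Z=(d\Phi(B)w)_k$ satisfies
$$
Z=e^{-i\Omega_kt}(1+o(1)),\qquad \dot Z=-i\omega_k(\zeta)Z+O_*(a^2)
$$
for all $t$. Taking $t=\pi/|\Omega_k-\omega_k(\zeta)|$ gives $\Omega_k-\omega_k(\zeta)=O_*(a^2)$. So we may replace $\Omega_k$ by $\omega_k(z^+)$.
\end{proof}

\begin{lemma}\label{L:5.2}
There are admissible parameters, with $I\to I^0$ as $\rho\to\infty$, such that for every triad
\begin{equation}\label{5.2}
\Omega_{k_1}+\Omega_{k_2}-\Omega_{k_0}=\nu(\beta_i),\qquad |B_{\beta_i}|=c .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{4.3}, the function $d_i=\Omega_{k_1}+\Omega_{k_2}-\Omega_{k_0}-\nu_i$ is $O_*(N^{-1})$ on the closed set of admissible parameters. Extend it continuously with the same bound, and set $d_i=0$ for $i>r$. We must solve $\xi_i=d_i$ and $|B_{\beta_i}|=c$.

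The quantities $\alpha_i\cdot(\omega(I)-\omega(I^0))$ are coordinates near $I^0$. Up to sign, $\xi_i-d_i$ differs from the $i$-th of them by $o(1)$. By \eqref{4.6}, $|B_{\beta_i}|-c$ has opposite signs at $x_i=1/2$ and $x_i=2$. The Poincar\'e--Miranda theorem gives a solution, which is necessarily admissible.
\end{proof}

We fix these parameters, and put $e_K=\exp(ik_K\cdot(x,y)-i\Omega_{k_K}t)$.

\subsection{A right inverse}

Let $A:\R_+\to\C^\Lambda$ satisfy $|A|+|A'|\le C$ and $|A(\tau)-A^\infty|\le Ce^{-\eta\tau/2}$, where $|A_K^\infty|=|\mathsf a_K^\infty|$. Let
$$
\theta(t)=\theta_0-\omega t+\vartheta(t),\qquad |\dot\vartheta|\le\la N^{-1/2}e^{-\gamma t},\qquad \vartheta(\infty)=0 .
$$
We write $B=B(\theta(t))$ and
$$
w=a\sum_KA_K(\la t)e_K,\qquad w^\infty=a\sum_KA_K^\infty e_K .
$$
For $\varkappa\in[\gamma,3\gamma]$ and $0\le j\le m$, let $\wn f=\sup_te^{\varkappa t}|f(t)|_j$. We use the same notation for $\R^{S'}$-valued functions.

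\begin{proposition}\label{P:5.3}
There is a linear map $f\mapsto(v,\phi)$, independent of $\varkappa$ and $j$, with $v(t)\in E_N$ and $\phi(t)\in\R^{S'}$, such that
\begin{gather}
\cL_Bv-dQ_B(w)v+i\phi\cdot\p_\theta B=f,\label{5.3}\\
\wn v\lesssim\la^{-1}\wn f,\qquad \wn\phi\lesssim\la^{-1}\big(\wn{\Pi f}+N^{-1/3}\wn f\big).\notag
\end{gather}
\end{proposition}
\begin{proof}
{\it Step 1. Resonances.} The local part of $\cT=dQ_B(w)$ is
$$
v\mapsto2\bar Bwv+2B\bar wv+2Bw\bar v .
$$
Each of its entries involves a harmonic $\alpha$ of $B$, which we may assume to satisfy $|\alpha|\le R$, and three wave vectors. These are two legs $k_\iota=(l_\iota,\kappa_\iota)$ and a top $k_0=k_1+k_2-p$, where $p=(p(\alpha),0)$. One of the three is some $k_K$: it is a leg in the first two terms and the top in the third. The entry links the other two modes. Its divisor is
\begin{equation}\label{5.4}
\Theta=\Omega_{k_1}+\Omega_{k_2}-\Omega_{k_0}-\nu(\alpha)=-2(k_1-p)\cdot(k_2-p)+O_*(1).
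\end{equation}
Up to negligible terms, the non-local part of $\cT$ cancels exactly the entries in which a leg equals $p$.

Call a remaining entry \emph{near} if $|\Theta|<N^{1/2}$. We claim that a near entry either comes from the first two terms and links two transverse modes, or links two high modes.

Consider first the third term. The legs are of size $O(N)$. If $\kappa_1\kappa_2\ne0$, then $|\kappa_1\kappa_2|\ge N^2$, and \eqref{5.4} shows that both legs are high. If $\kappa_1\kappa_2=0$, then $(l_1-p)(l_2-p)=O(N^{1/2})$, while $|l_1+l_2|\asymp N$. So one leg, say the first, has $l_1=p$. As it differs from $p$, it equals $(p,N\kappa_K)$ with $\kappa_K\ne0$. This vector is not in $\LL_N$, because $5\mid p$ and $5\nmid N\kappa_K$. So this case does not occur.

Consider now the first two terms, with $k_1=k_K$. If $\kappa_2=0$, then \eqref{5.4} forces $k_2=p$, which was excluded. If $\kappa_0=0$ and $\kappa_2\ne0$, then $l_2\sim N\kappa_K^2/l_K$ and $l_0\sim N|K|^2/l_K$, so both modes are high. This proves the claim.

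{\it Step 2. Normal form.} Let $\cS$ be the sum of the near entries of the first two terms that link transverse modes. It is self-adjoint and $O(a)$. Let $\cP$ be the sum of the other near entries for which $\alpha\in\Gamma$ and $|\Theta|<1/2$. By \eqref{4.6}, $\cP=O(\la)$.

Every other entry either has $|\Theta|\ge N^{1/2}$, or links two high modes and has $|\Theta|\gtrsim1$, by Lemma~\ref{L:4.5}. Dividing these entries by their divisors, we obtain an operator $\cX=O_*(a)$ such that
\begin{equation}\label{5.5}
(\p_t-\cA+i\cT)\,T(1+\cX)=T(1+\cX)(\p_t-\cA^0+i\cS+i\cP)+O_*(aN^{-1/2}).
\end{equation}
Indeed, the entries of $\cX$ that involve a low mode are $O_*(aN^{-1/2})$, which bounds $[H,\cX]$. The other errors come from $T-1$, from the derivatives of $A(\la t)$ and $\vartheta$, and from products of two terms of size $O_*(a)$. The reduced operator on the right of \eqref{5.5} commutes with $\Pi$, and we invert it on the two subspaces separately.

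{\it Step 3. The range of $1-\Pi$.} Here $\cA^0$ is skew-adjoint and commutes with the weight $\mathsf w$. The operator $\cS$ shifts wave vectors by $O(N)$, so its relative commutator with $\mathsf w^j$ is $O(aN/N')=o(\la)$. Hence the propagator of the reduced equation is bounded by $e^{C\la|t-t'|}$.

Let $\cS^\infty$ be the operator $\cS$ for $w=w^\infty$. A near entry of $\cS^\infty$ has a leg with first coordinate $p$, and a top with the same first coordinate as some $k_n$. By Lemma~\ref{L:3.1}(i) and (ii), it involves no $k_K$ with $K\notin\Lambda_0$.

Let $\cP^\infty$ be the part of $\cP$ with $w=w^\infty$, $\vartheta=0$, and $\alpha\in\{\beta_i\}$. By Lemma~\ref{L:4.4}, it only couples the two legs of each triad whose top $n$ is in $\Lambda_0$. By \eqref{5.2}, the coefficients of $e_K$ for such a pair satisfy a constant-coefficient system
$$
i\dot v_1=\la_n\bar v_2,\qquad i\dot v_2=\la_n\bar v_1,\qquad |\la_n|=\la|A_n^\infty|\ge8\gamma .
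$$
It is hyperbolic, with eigenvalues $\pm|\la_n|$. On the remaining modes, the propagator of $\p_t-\cA^0+i\cS^\infty$ is bounded by $e^{\gamma|t-t'|/2}$. Integrate the stable components forwards from a time $t_0$, and all the others backwards from infinity. This gives a right inverse of $\p_t-\cA^0+i\cS^\infty+i\cP^\infty$ on $[t_0,\infty)$, of norm at most $C/\la$.

For $t\ge t_0=C\la^{-1}\log\rho$ with $C$ large, $\cS-\cS^\infty$ and $\cP-\cP^\infty$ are $o(\la)$, by \eqref{4.6}. A Neumann series then gives a right inverse of the reduced operator on $[t_0,\infty)$. Continuing the solution backwards to $[0,t_0]$ costs a factor $e^{C\la t_0}=O_*(1)$.

{\it Step 4. The range of $\Pi$.} Given $f_0=\Pi f_0$, we first solve
$$
(\p_t-\cA)v_0+\phi\cdot\p_\theta B=Tf_0
$$
approximately, in the variables $Z=d\Phi(B)v_0$. Let $F=d\Phi(B)Tf_0$. We take $Z_k=\zeta_k\varrho_k$ with $\varrho_k$ real for $k\in S'$, and solve
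$$
\dot Z_k+i\omega_k(\zeta)Z_k=F_k\quad(k\notin S'),\qquad
\dot\varrho_k+i\big(d\omega_k(\zeta)Z+\phi_k\big)=F_k/\zeta_k\quad(k\in S').
$$
The functions $Z_k$ and $\varrho_k$ are obtained by integration from infinity. The imaginary part of the second equation then defines $\phi$. Thus $\wn{v_0}+\wn\phi\lesssim\la^{-1}\wn{f_0}$.

These equations would be exact if $\dot\theta$ were equal to $-\omega(\zeta)$. The difference is $O(\la N^{-1/2}+a^2)$, so the error is $O_*(N^{-1/2}\wn{f_0})$. By Lemma~\ref{L:5.1}, the function $\Pi T^{-1}v_0$ solves the reduced equation with source $f_0-\phi\cdot\Pi T^{-1}\p_\theta B$, with an error of the same size.

{\it Step 5. Conclusion.} Apply Steps~3 and~4 to the two components of $-iT^{-1}f$, add the solutions, and apply $T(1+\cX)$. By \eqref{5.5}, the result solves \eqref{5.3} with an error $O_*(N^{-1/2}\wn f)$. Here we use that $(1-\Pi)T^{-1}\p_\theta B$ is negligible and that $\cX\Pi=O_*(aN^{-1/2})$. A Neumann series removes the error. In Step~4, $\phi$ depends only on $\Pi T^{-1}f$, which gives the second estimate.
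\end{proof}

\section{Proof of Proposition~\ref{P:1.3}}\label{S:6}

{\it Step 1. The limiting solution.} Choose $\theta_0$ so that its components in $S$ agree with the angles of $b(0)$, wherever these are defined. Let $b_i=B_{\beta_i}e^{i\beta_i\cdot\theta_0}$. Going through the triads in order, choose complex numbers $\chi_K$ of modulus one such that
$$
\bar b_i\chi_{K_1}\chi_{K_2}=ic\,\chi_{K_0}.
$$
Put $A_K=\chi_K\mathsf a_K$. By \eqref{3.1},
\begin{equation}\label{6.1}
i\la A_K'=2a\sum_{K\text{ is the top}}\bar b_iA_{K_1}A_{K_2}+2a\sum_{K\text{ is a leg}}b_iA_{K_0}\bar A_{K_1}.
\end{equation}
Define
$$
\mathsf b(\theta,t)=\Phi^{-1}\Big(\zeta(\theta)+a\sum_{n\in\Lambda_0}A_n^\infty e^{-i\Omega_{k_n}t}\delta_{k_n}\Big).
$$
Then $b^+(t)=\mathsf b(\theta_0-\omega t,t)$ is a finite-gap solution.

The sum over $\Lambda_0$ is $O(a/N)$ in $h^{-1}$, and $O(aN^{m-1})=o(1)$ in $h^{m-1}$. Lemma~\ref{L:1.2}(i) and Proposition~\ref{P:1.1}(iii) therefore give
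\begin{equation}\label{6.2}
|\mathsf b-B-w^\infty|_m+|\p_\theta(\mathsf b-B)|_m\lesssim a/N .
\end{equation}
This holds for all angles and all phases of the $A_n^\infty$. It implies the second part of (a), since $aN^\sigma\to0$ and $I^0$ was taken close to the actions of $b$. It also implies (c), with $k=k_{K_*}$.

Next we prove (d). Let $b'$ be a solution on $\mathsf T(b^+)$. The operator $\cL_{b'}$ preserves one-dimensional functions and transverse functions. On the former, its propagator grows at most linearly in each $H^j$, $0\le j\le m$, by Proposition~\ref{P:1.1} and interpolation. So we integrate from infinity. On the latter, \eqref{5.1} and \eqref{6.2} show that it differs from $\cL_B-dQ_B(w^\infty)$ by $O_*(aN^{-1/2})$. We apply Proposition~\ref{P:5.3} with $A\equiv A^\infty$ and $\vartheta=0$, keep the transverse part, and use a Neumann series.

{\it Step 2. An approximate solution.} Let $\theta(t)$ be a path as in Proposition~\ref{P:5.3}. Up to negligible terms, $Q_B(w)-Q_B(w^\infty)$ is a sum of waves, each associated with a harmonic $|\alpha|\le R$ and two vectors of $\Lambda$. The terms $B|A_K|^2$ cancel. All coefficients are $O(a^2|B_\alpha|e^{-4\gamma t})$, and the divisors are given by \eqref{5.4}. By Lemma~\ref{L:3.1}(ii), there are three cases.

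If the two vectors neither belong to one triad nor are of the form $K',\tilde K'$ for two siblings, then $|\Theta|\ge N^2/C$.

If they belong to the $i$-th triad, the wave produced is high. The term of order $N$ in $\Theta$ vanishes only when $p(\alpha)=p_i$. In that case $\Theta=\nu(\beta_i-\alpha)$, by \eqref{5.2}. So $|\Theta|\gtrsim1$ unless $\alpha=\beta_i$, by Lemma~\ref{L:4.5}.

If they are $K',\tilde K'$, the wave produced is high by Lemma~\ref{L:3.1}(iii). The term of order $N$ vanishes only when
$$
p(\alpha)=\frac{l_{K'}h_{\tilde K'}+l_{\tilde K'}h_{K'}}{l_{K'}+l_{\tilde K'}}.
$$
Let $i$ be the number of the later of the two auxiliary triads, say that of $K$. Then $p(\alpha)/p_i$ tends to the non-integer in Lemma~\ref{L:3.1}(iii). For $\alpha\in\Gamma$, this ratio is either very large or an integer up to $o(1)$. Hence $\alpha\notin\Gamma$, and $|\Theta|\gtrsim1$.

Thus the only resonant terms are those of \eqref{6.1}, multiplied by $e^{\pm i\beta_i\cdot\vartheta}$. Dividing the other terms by their divisors, we obtain $w_2$, with $|w_2|_m\lesssim a^2e^{-4\gamma t}$, such that
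$$
i(\p_t-\cA^0)(w-w^\infty+w_2)=Q_B(w)-Q_B(w^\infty)+\cR_1+O_*(a^2N^{-1}e^{-4\gamma t}).
$$
Here $\cR_1$ is a combination of the $e_K$ with $|\cR_1|_m\le Ca\la|\vartheta|$. In particular, $\Pi\cR_1=0$.

{\it Step 3. The equation for the remainder.} We look for a solution
\begin{equation}\label{6.3}
U=\mathsf b(\theta(t),t)+T(\theta(t))(w-w^\infty+w_2)+v .
\end{equation}
The pair $(v,\vartheta)$ is taken in the set $\mathfrak B$ defined by $v(t)\in E_N$, $\vartheta(\infty)=0$, and
$$
|v|_m\le aN^{-4/5}e^{-3\gamma t},\qquad \|\p_tv\|_{L^2}\le N^2,\qquad |\dot\vartheta|\le\la N^{-9/10}e^{-3\gamma t}.
$$
We have $\cE(\mathsf b(\theta(t),t))=i\dot\vartheta\cdot\p_\theta\mathsf b$. By Lemma~\ref{L:5.1} and Step~2,
\begin{equation}\label{6.4}
\cE(U)=\cL_Bv-dQ_B(w)v+i\dot\vartheta\cdot\p_\theta B+\cR_1+\cR_2,
\end{equation}
where
$$
|\cR_1|_m\le Ca\la N^{-9/10}e^{-3\gamma t},\qquad |\cR_2|_m\lesssim a^2N^{-1}e^{-3\gamma t}.
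$$
To check the bound for $\cR_2$, we list its terms, omitting the factor $e^{-3\gamma t}$. Products of $w$ or $w^\infty$ with $T-1$, $w_2$, or the remainder in \eqref{6.2} are $O_*(a^2/N)$. So are the cubic terms and the errors from Lemma~\ref{L:5.1} and Step~2, because $a\le C/N$. The other terms containing $\dot\vartheta$ are smaller, by \eqref{6.2}. By \eqref{5.1}, a product of two factors of size $O_*(aN^{-4/5})$ is $O_*(a^2N^{-11/10})$. This covers the remaining terms.

{\it Step 4. A fixed point.} To $(v,\vartheta)\in\mathfrak B$, associate the set of all $(\tilde v,\tilde\vartheta)\in\mathfrak B$ such that
$$
\cL_B\tilde v-dQ_B(w)\tilde v+i\dot{\tilde\vartheta}\cdot\p_\theta B=-\cR_1-\cR_2,
$$
where $B$, $\cR_1$, and $\cR_2$ are computed from $(v,\vartheta)$. This set is convex. Proposition~\ref{P:5.3}, with $\varkappa=3\gamma$ and $j=m$, gives a solution with
$$
\wn{\tilde v}\lesssim aN^{-9/10},\qquad
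\wn{\dot{\tilde\vartheta}}\lesssim\la^{-1}\big(a^2N^{-1}+N^{-1/3}a\la N^{-9/10}\big)\lesssim\la N^{-1}.
$$
The bound on $\p_t\tilde v$ follows from the equation. So the set is non-empty for large $\rho$.

The convex set $\mathfrak B$ is compact for locally uniform convergence with values in $L^2\times\R^{S'}$. On $\mathfrak B$, this implies locally uniform convergence of $v$ in $L^\infty(\T^2)$ and weak-$*$ convergence of $\dot\vartheta$. The equation is affine in $\dot\vartheta$, so our set-valued map has closed graph. By the Kakutani--Fan--Glicksberg theorem~\cite{Fan}, it has a fixed point. By \eqref{6.4}, the corresponding function $U$ solves \eqref{1.1}.

{\it Step 5. Conclusion.} From \eqref{6.3} and the definition of $\mathfrak B$, we get $\|U-b^+\|_m\le C_Ne^{-3\gamma t}$ and
$$
\sup_t\|U-b^+\|_\sigma\lesssim N^{-9/10}+aN^\sigma .
$$
This proves (b) for large $\rho$. By \eqref{6.2},
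$$
U(0)=B(\theta(0))+w(0)+O_*(aN^{-4/5})
$$
in the norm $|\cdot|_m$. The error tends to zero in $H^s$, because $\|f\|_s\lesssim N^s|f|_m$. The first term converges in $H^m$ to $B^{I^0}(\theta_0)$, which is within $\e/2$ of $b(0)$ if $I^0$ was chosen close enough to the actions of $b$. Finally, $\|w(0)\|_s<\e/3$ for large $\rho$, by \eqref{3.3}. This proves the first part of (a) and completes the proof. \qed

\end{document}
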